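\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[subsection]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ku}{\mathbf{ku}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
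\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\ft}{\mathrm{ft}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\mon}{\mathrm{mon}}
\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\hc}{\mathrm{hc}}
\newcommand{\wh}{\mathrm{wh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GG}{\mathrm{GG}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}
\title{A Fourier transform for $G$-spectra of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over $\ell$-adic complex $K$-theory, the representations of a finite abelian $\ell$-group have a Fourier transform that exchanges the trivial and regular modules. We construct such a transform for finite groups of Lie type. It identifies the unipotent blocks of a group with those of its Langlands dual, and carries the trivial module to the Gelfand--Graev module. The result holds for general linear and unitary groups at every non-defining prime, and for all reductive groups at non-defining primes that do not divide the order of the Weyl group.
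\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite group can act on a module over a ring spectrum, and one can ask how modular representation theory changes when such coefficients are allowed. Feng, Treumann and Yuan \cite{FTY} asked this about Brou\'e's conjecture, and lifted Rouquier's equivalences for cyclic blocks to the sphere. Behind their question is the hope that the new coefficients, and the chromatic filtration in particular, will reveal structure in a block that cannot be seen over $\bZ_\ell$.

A first instance occurs at height one. Treumann \cite{Tr} showed that a finite abelian $\ell$-group and its Pontryagin dual have the same representations on perfect modules over $\ell$-adic $K$-theory. His equivalence exchanges the trivial module with the regular module, so it does not come from any Morita or derived equivalence.

In this paper we extend that equivalence to finite groups of Lie type, where Pontryagin duality becomes Langlands duality. We show that, over $K$-theory, the unipotent blocks of $G(\bF_q)$ are equivalent to those of the dual group $G^*(\bF_q)$. Permutation modules on flag varieties go to Gelfand--Graev modules, and the $K$-theory of compactified Deligne--Lusztig varieties goes to projective modules. For $\GL_n(q)$ and $\mathrm{GU}_n(q)$ the only condition is $\ell\nmid q$, so the defect groups can be far from abelian. For other groups we also assume that $\ell$ is prime to the order of the Weyl group. The statement is in \S\ref{subsec:main}. It does not settle any case of Brou\'e's conjecture.

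As in \cite{FTY}, the problem is to lift a classical equivalence to a ring spectrum. For a finite group the obstructions to such a lifting are torsion, and hard to control. We therefore lift an equivalence one categorical level higher. In \S\ref{sec:hecke} we express both sides as traces of Frobenius on monoidal categories that deform Soergel bimodules. In \S\ref{sec:center} we show that the obstruction groups for comparing these deformations are torsion-free. In \S\ref{sec:fourier} we use an Adams operation to conclude that the obstructions vanish.

\section{Langlands duality over $K$-theory}

\subsection{An example}
Take the simple group $H$ of order $168$ and the prime $\ell=7$, as in \cite{FTY}, but regard the group as $\GL_3(\bF_2)$. The principal block has three indecomposable projective modules, with characters
\[
P_1=\mathbf{1}+\mathbf{6},\qquad P_2=\mathbf{6}+\mathbf{8},\qquad P_3=\mathbf{8}+\mathbf{3}+\overline{\mathbf{3}}.
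\]
The last is the part of the Gelfand--Graev module in this block. The permutation modules on the partial flag varieties are $\one$, $P_1$ and $P_1\oplus P_2$.

Over $\bZ_7$, the trivial module has self-extensions in infinitely many degrees. Over $7$-adic $K$-theory its endomorphism ring is $K^0(BH)$. By Atiyah's theorem this is free of rank $3$, the number of classes of $7$-elements. The ranks of the groups of maps among $(\one,P_1,P_2)$ are therefore
\[
\begin{pmatrix}3&1&0\\1&2&1\\0&1&2\end{pmatrix},
\]
and this is also the Cartan matrix of $(P_3,P_2,P_1)$. Our theorem produces a self-equivalence of the block that carries the first list to the second.

For an example with nonabelian defect, take $\GL_2(\bF_3)$ and $\ell=2$. The trivial module and the permutation module on the projective line give the matrix $\left(\begin{smallmatrix}6&4\\4&8\end{smallmatrix}\right)$. So do the two projective modules induced from a nontrivial and from the trivial character of a Sylow $3$-subgroup.

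\subsection{Coefficients}
Let $k=\overline{\bF}_q$, of characteristic $p\neq\ell$. Fix a finite field $\bF$ of characteristic $\ell$ containing the $p$th roots of unity, and let $\cO$ be its ring of Witt vectors. Let $\bS$, $\ku$ and $\bK$ be the corresponding unramified extensions of the $\ell$-complete sphere, connective $K$-theory and periodic $K$-theory.

Following Quillen \cite{Qu}, we use the $\ell$-completed algebraic $K$-theory of $k$ as our model for $\ell$-adic connective $K$-theory. The $q$th power map of $k$ then gives an automorphism $\psi$ of the commutative $\bS$-algebra $\ku$. It acts on $\pi_{2j}\ku\cong\cO$ by $q^j$.

For a finite group $H$, let $\LMod(\bK[H])^{\ft}$ be the $\infty$-category of $\bK[H]$-modules of finite type, meaning perfect over $\bK$. Block idempotents and finitely generated projective modules lift uniquely from $\cO[H]$ to $\bS[H]$ \cite{FTY}, and so give blocks and projective modules over $\bK[H]$.

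\subsection{The Fourier transform}\label{subsec:main}
Let $G$ be a connected reductive group over $k$, with the Frobenius map $F$ of an $\bF_q$-structure. Fix an $F$-stable Borel subgroup $B=TU$ and maximal torus $T$. Let $W$ be the Weyl group, $|w|$ the length of $w$, and $w_0$ the longest element. A set $J$ of simple reflections determines a parabolic subgroup $P_J$, its Levi subgroup $L_J$, and $W_J\subset W$. Let $(G^*,F)$ be the dual group \cite{DL}. Throughout the paper we assume:
\begin{equation}\label{eq:hyp}
\text{$G$ is a product of general linear groups over $k$, or $\ell\nmid|W|$.}
\end{equation}
The first case includes the finite unitary groups. The assumption passes to $G^*$ and to Levi subgroups.

Let $b$ be the sum of the unipotent blocks of $G^F$. Its characters are the constituents of the Deligne--Lusztig characters $R_w(\theta)$ with $\theta$ of $\ell$-power order. Define $b^*$ in the same way for $G^{*F}$. When $J$ is $F$-stable, let $\GG_J$ be the $b^*$-part of the Harish-Chandra induction of a Gelfand--Graev module of $L_J^{*F}$. It is projective, and we regard it as a $\bK[G^{*F}]$-module. Under \eqref{eq:hyp} semisimple $\ell$-elements have connected centralizers, so its character is
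\begin{equation}\label{eq:GG}
\frac1{|W_J|}\sum_{w\in W_J}(-1)^{|w|}\sum_{\theta}R_w(\theta),
\end{equation}
where $\theta$ runs over the characters of $T^{*wF}$ of $\ell$-power order; see \cite[\S10]{DL} and \cite[Ch.~14]{DM}. We prove the following as Theorem \ref{thm:last}.

\begin{thm*}
There is a $\bK$-linear equivalence of stable $\infty$-categories
\[
\Phi:\LMod(\bK[G^F]b)^{\ft}\cong\LMod(\bK[G^{*F}]b^*)^{\ft}
\]
with $\Phi(\bK[G^F/P_J^F])\cong\GG_J$ for every $F$-stable $J$. It matches the indecomposable summands of the $\bK$-cohomology of the smooth compactified Deligne--Lusztig varieties $\overline X(s_1,\dots,s_r)$ with the indecomposable projective modules.
\end{thm*}

For a torus, $\Phi$ carries the trivial module to the regular module of the $\ell$-part of the dual torus, as Treumann's equivalence does. In general, taking endomorphisms of the trivial module gives:

\begin{cor*}
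As an associative $\bK$-algebra, $\bK^{BG^F}$ is the endomorphism algebra of the unipotent part of the Gelfand--Graev module of $G^{*F}$. In particular it is the base change of an associative $\bS$-algebra that is finite free over $\bS$.
\end{cor*}

When $\ell$ divides $|G^F|$, the theorem is false with $\cO$ or $\bS$ in place of $\bK$, because the endomorphisms of the trivial module are then not perfect over the coefficients. We do not know whether \eqref{eq:hyp} can be dropped. The first case it excludes would compare $\mathrm{SL}_2(\bF_3)$ with $\mathrm{PGL}_2(\bF_3)$ at $\ell=2$.

\subsection{Hecke categories vs. finite groups}
The theorem has precedents at two categorical levels.

{\it Finite groups.} On $\pi_0$, the Corollary is a form of the known comparison between the endomorphism ring of the Gelfand--Graev module and the representation ring of the dual group; see Bonnaf\'e--Kessar \cite{BK} and Li--Shotton \cite{LS}. Eteve \cite{Et2} compared the characters of certain projective modules with the intersection cohomology of Deligne--Lusztig varieties, and suggested a connection with Koszul duality.

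{\it Hecke categories.} Koszul duality \cite{BGS,BY} relates equivariant sheaves on the flag variety of $G$ to monodromic sheaves for $G^*$, by describing both with Soergel bimodules. Eberhardt \cite{Eb} and Eberhardt--Eteve \cite{EE} showed that $K$-theory is the natural cohomology theory on the equivariant side. Their duality is linear over an ordinary ring, the higher $K$-groups of a point having been removed. Eteve \cite{Et1} and Zhu \cite{Zhu} recovered the representations of $G^F$ as the trace of Frobenius on a Hecke category, following the work of Ben-Zvi and Nadler on character sheaves \cite{BN}.

To reach $\bK[G^F]$-modules we need a Koszul duality that keeps the higher homotopy of $\bK$, is coherently monoidal, and commutes with Frobenius. The description by Soergel bimodules gives this only on homotopy categories. Most of the paper is spent on the difference.

\section{Hecke categories in spectra}\label{sec:hecke}

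In \S\ref{subsec:sheaves}--\ref{subsec:two} we define two Hecke categories with spectral coefficients. In \S\ref{subsec:soergel} we relate them to Soergel bimodules, and in \S\ref{subsec:trace} to finite groups. We adapt standard arguments, and cite the results that concern only discrete coefficients.

\subsection{Sheaves}\label{subsec:sheaves}
We write $\Hom$ and $\End$ for mapping spectra, $[1]$ for suspension, and $h$ for the homotopy category. Let $\Lambda$ be one of $\bS,\bK,\cO,\bF$. For a $k$-variety $Y$, let $D(Y,\Lambda)$ be the $\infty$-category of $\ell$-complete \'etale hypersheaves of $\Lambda$-modules. These categories have the six operations, by Bachmann's rigidity theorem \cite{Ba}, and the formalism extends to quotient stacks \cite[\S3.4]{HM}. Tensor products involving them are $\ell$-completed, and $D(Y,\Lambda)=D(Y,\bS)\otimes_\bS\Lambda$.

We fix a generator of $\bZ_\ell(1)$. For $\Lambda\neq\bS$, Thom twists are then even shifts, and for $\Lambda=\bK$ they are trivial. Sheaves do not see purely inseparable maps, so we pass to perfections and treat $F$ as an automorphism.

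\subsection{Equivariant and monodromic sheaves}\label{subsec:two}
A sheaf on a $T$-torsor is \emph{monodromic} if it lies in the localizing subcategory generated by pullbacks from the base. Put
\[
\cH^{\eq}(\Lambda)=D(B\backslash G/B,\Lambda),\qquad
\cH^{\mon}(\Lambda)=\{\text{monodromic objects of }D(U\backslash G/U,\Lambda)\}.
\]
The left and right actions of $T$ give the same condition, as one sees on each Bruhat stratum. Both stacks have the form $Y\times_{BG}Y$, so both categories have a convolution product $*$.

The unit $\one$ of $\cH^\eq$ is the constant sheaf on the closed stratum. For $\cH^\mon$, let $n=\dim T$ and let $L=\varinjlim_m[\ell^m]_*\Lambda$, a sheaf on $T$. The limit of the tower of isogenies $[\ell^m]$ is acyclic, so every monodromic sheaf is canonically equivariant for it. Convolution with $L$ is therefore the tensor product with $\Gamma_c(T,L)\cong\Lambda[-n]$. Thus $\one=L[n]$ is a quasi-unit, and hence a unit \cite[\S5.4.3]{HA}.

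For a lattice $X$, write $\Lambda[[X]]=\varprojlim_m\Lambda[X/\ell^m]$.

\begin{lem}\label{lem:torus}
There are equivalences of commutative ring spectra
\[
\End_{\cH^\mon(\bS)}(\one)\cong\bS[[X_*(T)]],\qquad
\End_{\cH^\eq(\bK)}(\one)\cong\bK[[X^*(T)]],
\]
natural for pushforward, respectively pullback, along automorphisms of $T$. In the second, $\psi$ acts through $\psi$ on $\bK$ and multiplication by $q$ on the lattice.
\end{lem}

\begin{proof}
Both rings are computed in the Hecke categories of $T$, which are symmetric monoidal. Let $A=T[\ell^m]$. The Kummer map $T\to BA$ is a homomorphism, so $!$-pushforward along it is symmetric monoidal for convolution. It carries $\one$ to the unit $\bS[A]$. This gives compatible ring maps $\End(\one)\to\bS[A]$. Their limit is an equivalence, since $\Hom([\ell^m]_*\bS,L)\cong\bS[A]$.

For the second claim, $\bK^{BT}\to\varprojlim\bK^{BA}$ is an equivalence, because this is true in mod $\ell$ cohomology. Characters $A\to k^\times$ give a map of commutative rings $K(k)[A^\vee]\to K(k)^{BA}$, natural in $A$ and in $k$. By Atiyah's theorem it induces $\bK[A^\vee]\cong\bK^{BA}$. Frobenius raises characters to the $q$th power.
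\end{proof}

In either setting, choose a basis $x_i$ of the lattice and form the iterated cone
\[
\Kos=\one/(\ell,x_1-1,\dots,x_n-1).
\]
Up to a shift, this is the reduction mod $\ell$ of the constant sheaf on $T$, respectively of the pushforward of the constant sheaf along $BU\to BB$. It is a compact generator for the closed stratum. Let $\Delta_w$ be the extension by zero from the stratum $w$ of the constant sheaf in $\cH^\eq$, and of $L[n+|w|]$ in $\cH^\mon$. The objects $\Delta_w*\Kos$ are compact generators. Let $\cT$ be the thick subcategory generated by the $\Delta_w$.

\subsection{Soergel bimodules}\label{subsec:soergel}
In this subsection we form $\cH^\eq$ for $G$ and $\cH^\mon$ for $G^*$. Put
\[
X=X^*(T)=X_*(T^*),\qquad R=\cO[[X]],\qquad C_J=R\otimes_{R^{W_J}}R.
\]
By \eqref{eq:hyp}, $R$ is free of rank $|W_J|$ over $R^{W_J}$. Let $R_w$ be the bimodule $R$ with one action twisted by $w$. Let $\SBim$ be the full subcategory of $R$-bimodules generated by the $C_s$ under tensor products, sums and summands. We let Frobenius act by $F^*$ on $\cH^\eq$ and by $F_*$ on $\cH^\mon$. By the definition of the dual group, these induce the same automorphism of $X$.

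Both $\cH^\eq(\bK)$ and $\cH^\mon(\cO)$ have the following properties.
\begin{enumerate}
\item[(H1)] Each $\Delta_w$ is invertible, and $\Delta_v*\Delta_w\cong\Delta_{vw}$ when lengths add. Put $\nabla_w=(\Delta_{w^{-1}})^{-1}$.
\item[(H2)] For each simple reflection $s$ there is an object $B_s$, with cofiber sequences $\Delta_s\to B_s\to\one$ and $\one\to B_s\to\nabla_s$.
\item[(H3)] There is an exact monoidal functor $V$ from $\cT$ to $\End(\one)$-bimodules, compatible with Frobenius. The bimodules $V(\nabla_w)$ and $V(B_s)$ are free on each side, with $\pi_0$ equal to $R_w$ and $C_s$.
\end{enumerate}
Note that (H1) and (H2) make $\cT$ closed under convolution.

For $\cH^\mon(\cO)$ these are the basic facts of monodromic Soergel theory; see \cite{BY} for $\ell$-adic fields, \cite{BR} for modular coefficients, and \cite[\S4]{Zhu}, \cite{Et1} for integral ones. There $\nabla_w$ is the $*$-extension from the stratum, and $B_s$ is the indecomposable tilting sheaf. The functor is $V(c)=\Hom(M,c*M)$, where $M$ is the convolution of $\one$ with the Artin--Schreier sheaf of an $F$-stable generic character of the opposite unipotent subgroup.

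For $\cH^\eq(\bK)$, take $B_s$ to be the constant sheaf on $P_s$, and $\nabla_s$ the $*$-extension from its open stratum. Then (H2) follows from purity. Convolution with $B_s$ is $\pi^*\pi_*$ for a $\mathbf P^1$-bundle $\pi$, so $B_s*\nabla_s\cong B_s$ by homotopy invariance. Hence $\Delta_s*\nabla_s$ is the fiber of $B_s\to\nabla_s$, which is $\one$. The same holds in the other order, and (H1) follows. Take $V$ to be global sections. It is lax monoidal, and the projective bundle formula shows that $V(B_s)\otimes V(c)\to V(B_s*c)$ is an equivalence for all $c$. This gives (H3).

In both cases let $\cS$ be the full subcategory generated by the $B_s$ under convolution, sums and summands. It generates $\cT$ as a thick subcategory.

\begin{prop}\label{prop:soergel}
The functor $\pi_0V$ is a monoidal equivalence $h\cS\cong\SBim$. The mapping spectra in $\cS^\eq(\bK)$ are even, and those in $\cS^\mon(\cO)$ are discrete.
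\end{prop}

\begin{proof}
Call an object $\nabla$-filtered if it is an iterated extension of objects $\nabla_w$. The object $B_s$ is dualizable. Both it and its dual are extensions of $\one$ and $\nabla_s$, and also of $\one$ and $\Delta_s$. Since $\nabla_{sw}$ is either $\nabla_s*\nabla_w$ or $\Delta_s*\nabla_w$, convolution with $B_s$ or its dual preserves $\nabla$-filtered objects.

As $V$ preserves duals, it suffices to treat $\Hom(\one,c)$ for $\nabla$-filtered $c$. We have $\Hom(\one,\nabla_w)=\Hom(\Delta_{w^{-1}},\one)=0$ for $w\neq1$. So $\Hom(\one,c)$ is even, respectively discrete, and its $\pi_0$ is exact in $c$. It maps to the group of bimodule maps $R\to\pi_0V(c)$, which is left exact in $c$. The comparison is bijective for each $\nabla_w$, and hence for $c$.
\end{proof}

The constant sheaf $B_J$ on $P_J$ has $\pi_0V(B_J)=C_J$, by the Leray--Hirsch theorem. It belongs to $\cS^\eq(\bK)$. Indeed, pullback followed by the Gysin map along a Bott--Samelson resolution of $P_J/B$ is an element of the local ring $C_J$ that is invertible on the open stratum, so it is a unit. Thus $C_J\in\SBim$. We also write $B_J$ for the corresponding object of $\cS^\mon(\cO)$.

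Let $\cS^\mon(\bS)$ consist of the objects of $\cT\subset\cH^\mon(\bS)$ whose base change to $\cO$ lies in $\cS^\mon(\cO)$.

\begin{prop}\label{prop:sphere}
The category $\cS^\mon(\bS)$ is closed under convolution. Its mapping spectra are flat over $\bS$, and its homotopy category is $\SBim$.
\end{prop}

\begin{proof}
The sheaf $L$ is a sequential colimit of finite free local systems. So $\Hom(\Delta_w,-)$ lowers connectivity by a bounded amount. As an $\bS$-module, $\cO$ has finitely many cells in each degree. It follows that on bounded below sheaves, $\Hom(\Delta_w,-)$ is bounded below and commutes with $\otimes_\bS\cO$.

Suppose $c$ is bounded below and $c\otimes\cO\in\cT$. Its restriction to a stratum corresponds to a bounded below $\bS[[X]]$-module whose base change to $R$ is perfect. Such a module is perfect, so $c\in\cT$. This proves closure under convolution.

A mapping spectrum in $\cS^\mon(\bS)$ is bounded below, and its base change to $\cO$ is discrete and torsion-free. Hence it is flat, and base change is bijective on its $\pi_0$. It remains to lift $B_s$. By (H2) and Proposition \ref{prop:soergel}, $\Hom(\one,\Delta_s)$ is $(-1)$-connective over $\cO$. The Hurewicz theorem therefore lifts the extension class in $\pi_{-1}$ to $\bS$.
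\end{proof}

Let $\cS_1$ be $\cS^\eq(\bK)$, regarded as a $\ku$-linear additive $\infty$-category; its mapping spectra are thus replaced by their connective covers. Let $\cS_2$ be $\cS^\mon(\bS)\otimes_\bS\ku$, with mapping spectra $\ell$-completed. For an additive $\infty$-category $\cS$, let $\Mod(\cS)$ be the category of additive presheaves of spectra on it.

\begin{lem}\label{lem:recover}
The monoidal categories $\cH^\eq(\bK)$ and $\cH^\mon(\bK)$ are the quotients of $\Mod(\cS_1)\otimes_{\ku}\bK$ and $\Mod(\cS_2)\otimes_\ku\bK$ by the objects $c$ with $c*\Kos=0$.
\end{lem}

\begin{proof}
The monoidal functor $\Mod(\cS_1)\otimes\bK\to\cH^\eq(\bK)$ identifies the compact objects of the source with $\cT$. It is therefore an equivalence on the localizing subcategory generated by $\cT*\Kos$. The right orthogonal of that subcategory consists of the $c$ with $c*\Kos=0$. These go to zero, since $\Kos$ detects zero objects in the target. The same argument applies to $\cH^\mon(\bS)$, and we then extend scalars. Completing the mapping spectra at $\ell$ does not change the quotient.
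\end{proof}

\subsection{Traces}\label{subsec:trace}
Let $\varphi$ be $\mathrm{id}$, $F$ or $F^{-1}$, and let $\cH$ be either Hecke category of $G$. The trace $\Tr(\cH,\varphi)$ is the colimit of the $\varphi$-twisted cyclic bar construction. Write $G/_\varphi G$ for the quotient by twisted conjugation. Pullback to $G/_\varphi B$, respectively $G/_\varphi U$, followed by $!$-pushforward defines a functor
\[
\ch:\cH\to D(G/_\varphi G,\Lambda).
\]

\begin{prop}\label{prop:trace}
The functor $\ch$ induces a fully faithful functor $\Tr(\cH,\varphi)\to D(G/_\varphi G,\Lambda)$.
\end{prop}

\begin{proof}
For discrete coefficients see \cite{BN} and \cite[Theorem 4.97 and \S8]{Zhu}. We go through the argument to see that it applies over $\bS$, and hence over $\bK$.

Let $Z=Y\times_{BG}Y$ be the stack defining $\cH$. The K\"unneth formula holds for maps between compact generators, since these spectra are bounded below and it holds after $\otimes_\bS\bF$. So $\cH^{\otimes r}$ is the category of sheaves, respectively monodromic sheaves, on $Z^r$. The cyclic bar construction of $Z$ and its augmentation to $G/_\varphi G$ are formed in correspondences of stacks, independently of coefficients. Only the face maps are needed to map out of the colimit, so we obtain the stated functor.

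Each face map has the form $v_!u^*$. Here $u$ is a torsor under $B$ or $U$, and $v$ is a smooth fibration with fiber $G/B$ or $G/U$. Its right adjoint $u_*v^!$ preserves colimits. Between the stacks $Z^r$ it also preserves monodromic sheaves. By \cite[Corollary 4.7.5.3]{HA}, it suffices to check that this right adjoint commutes with the other structure maps. This is automatic for degeneracies, which act on different tensor factors.

A second face map $v'_!u'^*$ fits with the first into a grid of four cartesian squares. Since $v$ is smooth, $v^!$ commutes with $u'^*$ and $v'_!$. By smooth base change, $u_*$ commutes with $u'^*$. In the equivariant case $v'$ is proper, so $u_*$ commutes with $v'_!$. In the monodromic case $v'$ is a $T$-torsor $\pi$ followed by a proper map, and it is enough to check on sheaves pulled back along $\pi$. There the claim holds because $\pi_!\pi^*$ is the tensor product with the dualizable sheaf $\pi_!\Lambda$. The same computation shows that the right adjoint of $\ch$ is monodromic on the image of $\ch$.
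\end{proof}

By Lang's theorem, $D(G/_FG,\Lambda)$ is the category of $\ell$-complete $\Lambda[G^F]$-modules. Replacing $F$ by $F^{-1}$ only composes $\ch$ with inversion on $G$ and a power of Frobenius, so we need not distinguish them. In the monodromic case, $\ch(\Delta_w)$ is the principal $T^{wF}$-block of the compactly supported cohomology of the Deligne--Lusztig variety $Y(\dot w)$, shifted by $|w|$. Over $\cO$ its character is
\begin{equation}\label{eq:DL}
(-1)^{|w|}\sum_{\theta\text{ of $\ell$-power order}}R_w(\theta).
\end{equation}

\begin{thm}[Eteve \cite{Et2}, Zhu \cite{Zhu}]\label{thm:tilting}
For $c\in\cS^\mon(\cO)$, the complex $\ch(c)$ is a finitely generated projective $\cO[G^F]b$-module in degree zero. These modules generate the derived category of $\cO[G^F]b$.
\end{thm}

\begin{cor}\label{cor:trace}
For both $\cH=\cH^\eq(\bK)$ and $\cH=\cH^\mon(\bK)$, the trace of Frobenius on $\cH$ is the category of $\ell$-complete $\bK[G^F]b$-modules.
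\end{cor}

\begin{proof}
For $c\in\cS^\mon(\bS)$, the module $\ch(c)$ is bounded below and has projective reduction, so it is projective. By Theorem \ref{thm:tilting}, every indecomposable projective in $b$ is a summand of one of these. This settles the monodromic case.

The category $\cH^\mon$ is generated by the pullbacks of the objects $\Delta_w\in\cH^\eq$. By the projection formula, $\ch$ of such a pullback is the equivariant $\ch(\pi_!\Lambda*\Delta_w)$, where $\pi:BU\to BB$. The objects $\pi_!\Lambda*\Delta_w$ generate $\cH^\eq$. So the two traces have the same image.
\end{proof}

\section{The center of the category of Soergel bimodules}\label{sec:center}

In this section we determine what we need about the obstruction groups. In \S\ref{subsec:ch} we express them through character sheaves. In \S\ref{subsec:mirabolic}--\ref{subsec:whittaker} we filter them by Whittaker coefficients, and in \S\ref{subsec:torus} we compare them with those of the torus. For related computations in characteristic zero, see Ho--Li \cite{HL}.

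\subsection{Statement}
Let $E$ be the complex of derived endomorphisms of the unit in the $\cO$-linear Drinfeld center of $\Mod(\SBim)$. Concretely,
\begin{equation}\label{eq:tot}
E=\Tot_r\End\bigl(*:\SBim^{\otimes r}\to\SBim\bigr),
\end{equation}
where $\End$ means derived natural transformations. Let $E_T$ be the same complex for the subcategory of finite free $R$-modules. Restriction gives a map $\rho:E\to E_T$.

\begin{thm}\label{thm:center}
The cohomology of the cofiber of $\rho$ is torsion-free and concentrated in even degrees.
\end{thm}

Both complexes are $\ell$-complete, and their formation commutes with reduction mod $\ell$. So it suffices to show that, mod $\ell$, both are even and $\rho$ is injective on cohomology. \emph{For the rest of this section the coefficients are $\bF$.} We write $R=\bF[[X]]$ and $\cH=\cH^\mon(\bF)$, and we drop the star from $G^*$. A superscript $*$ on a complex denotes its $\bF$-linear dual.

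The ring $R$ is relatively perfect over a polynomial ring. Its Hochschild homology $\mathrm{HH}(R)$ is therefore exterior over $R$ on $n$ classes of homological degree one. Hence $E_T=\End_{\mathrm{HH}(R)}(R)$ is even.

Soergel bimodules form an $R^W$-linear monoidal category, so $H^*(E)$ is an $R^W$-module. The main step is:

\begin{prop}\label{prop:even}
$H^*(E)$ is concentrated in even degrees and is torsion-free over $R^W$.
\end{prop}

\subsection{Character sheaves}\label{subsec:ch}
Let $\Ch=\Tr(\cH,\mathrm{id})$. By Proposition \ref{prop:trace} it is a full subcategory of $D(G/G,\bF)$, compactly generated by the images of compact objects of $\cH$. For $\cF\in\Ch$, put
\[
\tau(\cF)=\Gamma_c(BG,\cF|_1).
\]
Let $\cE\in\Ch$ be the object that represents $\cF\mapsto\tau(\cF)^*$.

\begin{lem}\label{lem:E}
There is an $R^W$-linear isomorphism $H^*(E)\cong H^*(\tau(\cE)^*)$.
\end{lem}

\begin{proof}
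As in Lemma \ref{lem:recover}, $\cH$ is a localization of $\Mod(\cS)$ in which $\cS$ remains a full subcategory. So \eqref{eq:tot} also computes the endomorphisms of the unit in the center of $\cH$.

A functional on the trace is the same as a map of $\cH$-bimodules from $\cH$ to its dual. For $\tau$ this map is given by the pairing
\[
\tau(\ch(a*c))=\Gamma_c(U\backslash G/U,\iota^*a\otimes c),
\]
where $\iota$ is inversion. The pairing is perfect: by base change, a copairing is the $!$-pushforward of the constant sheaf along the diagonal, convolved with $\one\boxtimes\one$. Thus the center of $\cH$ is the category of colimit-preserving functors $\Ch\to\Mod(\bF)$, and its unit is $\tau$. Since $\tau$ is finite-dimensional on compact objects,
\[
E\cong\End(\tau)\cong\End(\cE)\cong\tau(\cE)^*.
\]
On each term $R^W$ acts through the action of the center on $\Ch$.
\end{proof}

We also regard objects of $\Ch$ and $\cH$ as sheaves on $G$, and convolve them there. Let $e$ be the constant sheaf on $U$, shifted so as to be idempotent. The Harish-Chandra transform is $\hc(\cF)=\cF*e$. Base change in the grid from Proposition \ref{prop:trace} shows that it carries $\Ch$ into $\cH$.

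For a $T$-torsor $\pi$ we have $\pi_*\cong\pi_![n]$ on monodromic sheaves. (For $\mathbf G_m$, embed in the associated line bundle and contract to the zero section.) It follows that $\hc$ is left adjoint to $\ch$, up to a shift. On the other hand $\Hom(\ch(c),\cE)$ is a shift of the dual of the stalk $c_1$. So the \emph{right} adjoint $\ch^R$ carries $\cE$ to a shift of $\one$.

The next lemma compares the two adjoints. It is a form of a theorem in \cite{BFO,CY,GIT}, which we deduce here from Proposition \ref{prop:trace}.

\begin{lem}\label{lem:twist}
Up to a shift, $\hc\cong\ch^R(-)*\Delta_{w_0}*\Delta_{w_0}$ on $\Ch$. In particular $\hc(\cE)$ is a shift of $\Delta_{w_0}*\Delta_{w_0}$, compatibly with $R^W$.
\end{lem}

\begin{proof}
Let $m:\cH\otimes\cH\to\cH$ be convolution, a map of bimodules for the outer actions. As $\cH$ is generated by invertible objects, any colimit-preserving right adjoint of a bimodule map is again a bimodule map. This applies to $m^R$. Let $\kappa$ be the value at $\one$ of the corresponding right adjoint for $T$. It is a shift of the pullback of $L$ along $T\times T\to T$.

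Since $\Hom(\Delta_v,\nabla_w)=0$ for $v\neq w$, the $!$-restrictions of $m^R(\one)$ to the strata give it a filtration with pieces $\nabla_w*\kappa*\nabla_{w^{-1}}$. Consequently $m^R(a)=m^R(\one)*a$ is compact when $a$ is. So $m^R$ has a right adjoint that is a bimodule map. It must have the form $a\otimes c\mapsto a*d*c$, where
\[
\Hom(a,d)=\Hom(m^R(\one)*a,\one\otimes\one).
\]

Now $m^R(\one)\cong\Delta_{w_0}*m^R(\one)*\nabla_{w_0}$. It therefore has a second filtration, with pieces
\[
\Delta_{w_0w}*\kappa*\nabla_{w^{-1}}*\nabla_{w_0}.
\]
Considering supports in the first factor, only $w=w_0$ contributes to $\Hom(a,d)$. The $*$-pushforward of $L\boxtimes L$ to $T$ is $L$, so that contribution is a shift of $\Hom(\nabla_{w_0}*\nabla_{w_0}*a,\one)$. Hence $d$ is a shift of $\Delta_{w_0}*\Delta_{w_0}$.

Tensoring these adjunctions with the diagonal bimodule turns $m$ into $\ch$. We find that $\ch(-*d)$ is right adjoint to $\ch^R$. Therefore $\ch^R(-)*d$ is left adjoint to $\ch$.
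\end{proof}

\subsection{The mirabolic filtration}\label{subsec:mirabolic}
Let $N$ be a normal unipotent subgroup of $H\subset G$, and let $f:N\to\mathbf G_a$ be an $H$-invariant homomorphism. Write $\mathcal L_f$ for the pullback of an Artin--Schreier sheaf, and put
\[
\tau(H,N,f)(\cF)=\Gamma_c(N/H,\cF\otimes\mathcal L_f),
\]
where $H$ acts by conjugation. Let $f_J:U\to\mathbf G_a$ be the sum of the simple root coordinates in $J$, and $Z_J$ the connected center of $L_J$. Set $\tau_J=\tau(Z_JU,U,f_J)$.

\begin{lem}\label{lem:mirabolic}
The functor $\tau$ belongs to the smallest class $\mathcal A$ of functors that contains the $\tau_J$ and is closed under even shifts, extensions and retracts.
\end{lem}

\begin{proof}
Suppose $\ell\nmid|W|$. The functor $\tau_\varnothing$ is the pairing with the Springer sheaf. Up to an even shift, the skyscraper at $1$ maps to and from the Springer sheaf. The composite is the self-intersection number $\pm|W|$ of the fiber $G/B$. So $\tau$ is a retract of an even shift of $\tau_\varnothing$.

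For general linear groups we expand along columns, as in \cite{BZ,CN}. The factors of a product can be treated one at a time, so let $G=\GL_n$. Let $N_m\subset U$ consist of the matrices whose upper left $m\times m$ block is the identity. For $J\subset\{m,\dots,n-1\}$, let $Z_{m,J}$ be the group of diagonal matrices with $t_i=1$ for $i<m$ and $t_i=t_{i+1}$ for $i\in J$. Put
\[
H_{m,J}=(\GL_{m-1}\times Z_{m,J})\ltimes N_{m-1},\qquad
\sigma_{m,J}=\tau(H_{m,J},N_m,f_J).
\]
Then $\sigma_{1,J}=\tau_J$. Since $G/H_{n,\varnothing}$ is a projective space, $\tau$ is a retract of $\sigma_{n,\varnothing}$. We show that $\sigma_{m,J}\in\mathcal A$ by induction on $m$.

Write $N_{m-1}=A\ltimes N_m$, where $A\cong\mathbf G_a^{m-1}$ is the $m$th column. Each linear form $\xi$ on $A$ gives a character $f_J+\xi$ of $N_{m-1}$. Integrating $\mathcal L_{f_J+\xi}$ over $\xi$ gives an even shift of $\mathcal L_{f_J}|_{N_m}$, extended by zero. The group $H_{m,J}$ has two orbits on the $\xi$, so an even shift of $\sigma_{m,J}$ is an extension of their two contributions.

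The stabilizer of $\xi=u_{m-1,m}$ is $H_{m-1,J\cup\{m-1\}}$, so the open orbit contributes $\sigma_{m-1,J\cup\{m-1\}}$. The orbit $\xi=0$ contributes $\tau(H_{m,J},N_{m-1},f_J)$. This is a retract of $\sigma_{m-1,J}$, because $H_{m,J}/H_{m-1,J}$ is a projective space.
\end{proof}

\subsection{Whittaker coefficients}\label{subsec:whittaker}
Put $\wh_J(\cF)=\Gamma_c(U,\cF\otimes\mathcal L_{f_J})$.

\begin{lem}\label{lem:whittaker}
There is an object $\Xi\in\cS$ such that, naturally in $\cF\in\Ch$ and up to an even shift,
\[
\wh_J(\cF)^{\oplus|W_J|}\cong(\hc(\cF)*\Xi)_1.
\]
\end{lem}

\begin{proof}
We suppress even shifts. Conjugate $(U,f_J)$ by the longest element of $W_J$ to get a pair $(N,\chi)$. Let $e_\chi$ be the idempotent Artin--Schreier sheaf on $N$ for which $\wh_J(\cF)=(\cF*e_\chi)_1$. Let $\cN$ be the category of monodromic sheaves on $G/U$, and put
\[
g=-*e_\chi,\qquad f=-*e.
\]
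Let $\cW$ be the localizing subcategory of sheaves on $G$ generated by $g(\cN)$. The Whittaker sheaf on the open $N$-orbit in $P_J/B$ is clean, since no other orbit there supports one. Hence the $!$- and $*$-averages along $(N,\chi)$ agree on $\cN$, and $f:\cW\to\cN$ is left adjoint to $g$.

We have $fg=-*\Xi$, where $\Xi=fg(\one)\in\cH$ is supported on $P_J$. For $c\in\cT$ supported on $P_J$, the adjunction identifies $\Hom(\Xi,c)$ with the functor $V(c)$ for $L_J$. The element $1\in C_J$ thus gives a map from $\Xi$ to the object $B_J$ for $L_J$. By Proposition \ref{prop:soergel}, $B_J$ corepresents the same functor. So the cone has no maps to any $\nabla_w$ with $w\in W_J$, and it vanishes. Therefore $\Xi\in\cS$ corresponds to $C_J$, and
\begin{equation}\label{eq:XiXi}
\Xi*\Xi\cong\Xi\otimes_{R^{W_J}}R,
\end{equation}
where the last factor $R$ acts by the monodromy in the middle.

Choose a basis $r_i$ of $R$ over $R^{W_J}$. For $\cG\in\cW$, the ring $R$ acts on $f\cG$ by right monodromy. Composing the unit $\eta$ of the adjunction with the $g(r_i)$ gives
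\[
\vartheta:\cG^{\oplus|W_J|}\to gf\cG.
\]
We claim that $\vartheta$ is an isomorphism. We may take $\cG=g(a)$ with $a$ compact. The cone then lies in the thick subcategory generated by $g(\cN)$, on which $f$ is conservative by adjunction. So it suffices to treat $f\vartheta$.

Put $y=f\cG=a*\Xi$. It is compact, so $A=\pi_0\End(y)$ is finite-dimensional. By \eqref{eq:XiXi}, $fgy\cong y\otimes_{R^{W_J}}R$. Thus $f\eta$ is an element $\mu$ of the algebra $A\otimes_{R^{W_J}}R$, and $f\vartheta$ is the endomorphism it defines. The counit $fgy\to y$ is natural in $y$, so it is the action map of $R$ followed by an element of $A$. By the triangle identity, the image of $\mu$ under $A\otimes_{R^{W_J}}R\to A$ has a left inverse, and so is a unit. The kernel of this ring map is nilpotent. Hence $\mu$ is a unit, which proves the claim.

Next we show that $\cF*e_\chi\in\cW$. We may take $\cF=\ch(c)$ with $c$ pulled back from $B\backslash G/B$. Then $\cF$ is the integral over $G/U$ of the conjugates of $c$. Stratifying by $NT$-orbits filters $\cF*e_\chi$ by left convolutions of the sheaves $c*\delta_{\dot w}*e_\chi$. These sheaves are left $B$-equivariant and right $(N,\chi)$-equivariant. The standard objects of that category are $g$ of standard objects on $B\backslash G/B$, so it lies in $\cW$. Finally, $\cW$ is closed under left convolution.

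Apply $\vartheta$ to $\cF*e_\chi$ and take the stalk at $1$. The stalk at $1$ of a convolution is invariant under cyclic permutation, and $\cF$ commutes with all sheaves on $G$. So
\[
\wh_J(\cF)^{\oplus|W_J|}\cong(\cF*e_\chi*e*e_\chi)_1\cong(\cF*e*e_\chi*e)_1=(\hc(\cF)*\Xi)_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:even}]
By Lemmas \ref{lem:twist} and \ref{lem:whittaker}, $\wh_J(\cE)$ is a summand of $(\Delta_{w_0}*\Delta_{w_0}*\Xi)_1$, up to a shift whose parity does not depend on $J$. As in Proposition \ref{prop:soergel}, $\Delta_{w_0}*\Xi$ is a summand of an iterated extension of objects $\Delta_v$. The stalk $(\Delta_{w_0}*\Delta_v)_1$ vanishes for $v\neq w_0$. For $v=w_0$ it is a shift of the stalk of $L$, whose dual is $R$. So $\wh_J(\cE)^*$ is a torsion-free $R^W$-module in a single degree, of parity independent of $J$.

Up to an even shift, the cohomology of $\tau_J(\cE)^*$ is then $\wh_J(\cE)^*\otimes H^*(BZ_J)$. It is torsion-free and has the same parity. These two properties pass to extensions and retracts, so by Lemmas \ref{lem:E} and \ref{lem:mirabolic} they hold for $E$. The parity is even, because $H^0(E)\neq0$.
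\end{proof}

\subsection{Restriction to the torus}\label{subsec:torus}

\begin{proof}[Proof of Theorem \ref{thm:center}]
After Proposition \ref{prop:even}, it remains to show that the kernel of $H^*(\rho)$ is $R^W$-torsion.

Let $\bH=\Mod(\cS)$, a rigid monoidal category whose compact objects form $\cT$. Let $m:\bH\otimes_{\Mod(R)}\bH\to\bH$ be the product. Then $E_T$ is the complex of endomorphisms of $m$ as a bimodule functor. The composite $P=mm^R$ is an object of the center of $\bH$, and $\rho$ is the map
\[
\Hom(\one,\one)\to\Hom(P,\one)
\]
induced by the counit $\epsilon$. The ring $R$ acts on $P$ through the middle of the tensor product. Choose a basis $r_i$ of $R$ over $R^W$ with $r_1=1$, and let $Q$ be the cone of
\[
(\epsilon\circ r_i)_i:P\to\one^{\oplus|W|}.
\]
The kernel of $H^*(\rho)$ is a subquotient of $H^*\Hom(Q,\one)$.

We examine the object of $\bH$ underlying $Q$. The objects $\Delta_v\otimes\Delta_w$ form a finite semiorthogonal set of generators, each with endomorphisms $R$. The complexes of maps between them are perfect over $R$, and so are the complexes
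\[
\Hom(\Delta_v\otimes\Delta_w,m^R(\one))=\Hom(\Delta_v,\nabla_{w^{-1}}).
\]
Hence $m^R(\one)$ is compact, and so is the object underlying $Q$.

For $v\neq w$, the cohomology of $\Hom(\Delta_v,\Delta_w)$ is killed by every $v(r)-w(r)$. After tensoring with the fraction field of $R^W$, the $\Delta_w$ therefore become orthogonal, and $m^R(\one)$ becomes $\bigoplus_w\Delta_w\otimes\Delta_w^{-1}$. The map defining $Q$ becomes the matrix $(w(r_i))$, which is invertible by Galois theory. So some nonzero $d\in R^W$ kills the object underlying $Q$.

As in \eqref{eq:tot}, $\Hom(Q,\one)$ is the totalization of a cosimplicial complex of natural transformations. Its terms are uniformly bounded below in cohomological degree, and their cohomology is killed by $d$. Each $H^i\Hom(Q,\one)$ is therefore killed by a power of $d$.
\end{proof}

\section{Koszul duality and the Fourier transform over $\bK$}\label{sec:fourier}

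We return to coefficients in $\cO$. In \S\ref{subsec:lifts} we prove a uniqueness theorem for lifts of $\SBim$ to $\ku$. The use of an automorphism with distinct weights to kill obstructions is familiar from proofs of formality. Theorem \ref{thm:center} is what allows it to work integrally. In \S\ref{subsec:final} we take the trace of Frobenius.

\subsection{Lifts of Soergel bimodules}\label{subsec:lifts}
Let $\cS_T$ be the monoidal $\infty$-category of finite free $\ku[[X]]$-modules. Let $\psi$ act on it through $\ku$, fixing $X$.

\begin{dfn}
A \emph{$\psi$-lift} of $\SBim$ is a $\ku$-linear additive monoidal $\infty$-category $\cS$ under $\cS_T$, whose mapping spectra are flat over $\ku$, together with:
\begin{enumerate}
\item a monoidal equivalence $h\cS\cong\SBim$ under $h\cS_T$;
\item a $\psi$-semilinear monoidal automorphism of $\cS$ that extends the one of $\cS_T$, and a monoidal isomorphism of the induced automorphism of $\SBim$ with the identity.
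\end{enumerate}
\end{dfn}

\begin{thm}\label{thm:unique}
Let $\cS$ and $\cS'$ be $\psi$-lifts of $\SBim$. The space of $\ku$-linear monoidal equivalences $\cS\to\cS'$, under $\cS_T$ and over $\SBim$, is nonempty and connected.
\end{thm}

\begin{proof}
By flatness, any $\ku$-linear functor over $\SBim$ is an equivalence. Let $Y_j$ be the space of $\ku$-linear monoidal functors $\cS\to\cS'\otimes_\ku\tau_{\le2j}\ku$, under $\cS_T$ and over $\SBim$. Then $Y_0$ is a point, and the space in question is $\varprojlim Y_j$.

For a connective perfect $\cO$-module $M$, let $\cO\oplus M$ be the trivial square-zero extension. Let $\Der(M)$ be the space of $\cO$-linear monoidal sections, under $h\cS_T$, of
\[
\SBim\otimes_\cO(\cO\oplus M)\to\SBim.
\]
Put $M_j=\pi_{2j}\ku[2j+1]$. The Postnikov tower gives $\psi$-equivariant pullback squares of commutative rings \cite[\S7.4.1]{HA}:
\[
\tau_{\le2j}\ku\cong\tau_{\le2j-2}\ku\times_{\cO\oplus M_j}\cO.
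\]
Tensoring them with $\cS'$ gives $\psi$-equivariant fiber sequences
\begin{equation}\label{eq:tower}
Y_j\to Y_{j-1}\to\Der(M_j).
\end{equation}

We compute the homotopy groups of $\Der(M)$. For a map $u:A\to A'$ of associative algebras in a presentably symmetric monoidal $\infty$-category, the loop space of the space of algebra maps at $u$ is the fiber of $\mathfrak Z(u)^\times\to A'^\times$. Here $\mathfrak Z(u)$ is the centralizer \cite[Theorem 5.3.2.5]{HA}. Apply this, in additive $\cO$-linear categories, to the zero section $u$ and to its restriction $u_T$ to $h\cS_T$, and loop once more. We find that $\Omega^2\Der(M)$ is the $M$-linear part of the fiber of
\[
\mathrm{Aut}_{\mathfrak Z(u)}(\one)\to\mathrm{Aut}_{\mathfrak Z(u_T)}(\one).
\]
In other words, it is $\Omega^\infty$ of the fiber of $\rho\otimes M$. Also $\Der(M)\cong\Omega^2\Der(M[2])$. Writing $C$ for the cofiber of $\rho$, we obtain
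\[
\pi_i\Der(M_j)\cong H^{2j+2-i}(C)\otimes_\cO\pi_{2j}\ku.
\]
By Theorem \ref{thm:center}, $\pi_0\Der(M_j)$ is torsion-free and $\pi_1\Der(M_j)=0$. Since $\psi$ acts trivially on $\SBim$, it acts on $\pi_0\Der(M_j)$ by $q^j$.

Suppose that $Y_{j-1}$ is nonempty and connected, where $j\geq1$. Its image in $\pi_0\Der(M_j)$ is a single element, fixed by $\psi$. That element is killed by $q^j-1$, so it is zero. By \eqref{eq:tower}, the fibers of $Y_j\to Y_{j-1}$ are then nonempty and connected. Thus every $Y_j$ is connected, and the maps in the tower are surjective on $\pi_1$. The limit is nonempty and connected.
\end{proof}

\begin{cor}\label{cor:koszul}
There is a $\bK$-linear monoidal equivalence $\cH^\eq_G(\bK)\cong\cH^\mon_{G^*}(\bK)$ that intertwines the two actions of Frobenius and induces the identity on Soergel bimodules.
\end{cor}

\begin{proof}
We check that the categories $\cS_1$ and $\cS_2$ of \S\ref{subsec:soergel} are $\psi$-lifts. Lemma \ref{lem:torus} and Propositions \ref{prop:soergel} and \ref{prop:sphere} provide everything except the automorphism. The category $\cS_2$ is defined over $\bS$, so $\psi$ acts on it through the coefficients.

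For $\cS_1$, let $F_0$ be a split Frobenius of $(G,B,T)$ over $\bF_q$, and use $\psi\circ(F_0^*)^{-1}$. By Lemma \ref{lem:torus}, this restricts to the given automorphism of $\cS_T$. It commutes with global sections and is trivial on $R$, so it is isomorphic to the identity on $\SBim$.

Theorem \ref{thm:unique} now gives an equivalence $\kappa:\cS_1\to\cS_2$. The automorphisms $F^*$ of $\cS_1$ and $F_*$ of $\cS_2$ agree on $\cS_T$ by Lemma \ref{lem:torus}, and on $\SBim$ by (H3). So $F_*^{-1}\kappa F^*$ is another point of the same connected space, and $\kappa F^*\cong F_*\kappa$ as monoidal functors. Now apply Lemma \ref{lem:recover}.
\end{proof}

\subsection{The equivalence of blocks}\label{subsec:final}
Finite type modules are not all compact, but Tate vanishing gives them an intrinsic description.

\begin{lem}\label{lem:ft}
Let $H$ be a finite group. An $\ell$-complete $\bK[H]$-module $M$ has finite type if and only if $M/\ell$ is compact among $\ell$-complete $\bK[H]$-modules.
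\end{lem}

\begin{proof}
On $\ell$-complete $\bK[H]$-modules, homotopy fixed points agree with completed homotopy orbits \cite{HS}, and so preserve colimits. If $M$ has finite type, then $\Hom(M/\ell,-)=((M/\ell)^\vee\otimes-)^{hH}$, and $M/\ell$ is compact.

Conversely, restriction to the trivial group preserves compact objects, since coinduction preserves colimits. So if $M/\ell$ is compact, its homotopy groups are finite. As $M$ is complete, its homotopy groups are then finitely generated over $\cO$, and $M$ is perfect over $\bK$.
\end{proof}

\begin{thm}\label{thm:last}
Assume \eqref{eq:hyp}. There is a $\bK$-linear equivalence
\[
\Phi:\LMod(\bK[G^F]b)^\ft\cong\LMod(\bK[G^{*F}]b^*)^\ft
\]
with the following properties.
\begin{enumerate}
\item It induces a bijection, on isomorphism classes, from the indecomposable summands of the modules $\Gamma(\overline X(s_1,\dots,s_r),\bK)$ to the indecomposable projective modules.
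\item For every $F$-stable $J$, we have $\Phi(\bK[G^F/P_J^F])\cong\GG_J$.
\end{enumerate}
\end{thm}

\begin{proof}
Take the trace of Frobenius in Corollary \ref{cor:koszul}. By Corollary \ref{cor:trace}, we obtain an equivalence $\Phi$ between the categories of $\ell$-complete modules, with $\Phi\circ\ch\cong\ch\circ\kappa$. It preserves finite type by Lemma \ref{lem:ft}.

On the equivariant side, proper base change gives
\[
\ch(B_{s_1}*\cdots*B_{s_r})\cong\Gamma(\overline X(s_1,\dots,s_r),\bK).
\]
On the monodromic side, $\ch$ of the same Soergel bimodule is projective, and every indecomposable projective occurs as a summand (Theorem \ref{thm:tilting} and the proof of Corollary \ref{cor:trace}). This proves (1).

For (2) we follow $B_J$. On the equivariant side, $\ch(B_J)$ is the $\bK$-cohomology of
\[
\{gB:g^{-1}F(g)\in P_J\}=G^F\times^{P_J^F}P_J/B.
\]
By \eqref{eq:hyp}, $\bK^0(P_J/B)$ has a basis of classes coming from $R$, and these are $P_J$-equivariant. Therefore $\ch(B_J)\cong\bK[G^F/P_J^F]^{\oplus|W_J|}$.

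On the monodromic side, the tilting sheaf $B_J$ is filtered by the $\Delta_w$ for $w\in W_J$. Each occurs once, because $C_J$ is generically $\bigoplus_{w\in W_J}R_w$. By \eqref{eq:DL} and \eqref{eq:GG}, the projective module $\ch(B_J)$ has the same character as $\GG_J^{\oplus|W_J|}$, and so is isomorphic to it. Hence
\[
\Phi(\bK[G^F/P_J^F])^{\oplus|W_J|}\cong\GG_J^{\oplus|W_J|}.
\]
The Krull--Schmidt property for projective modules gives (2).
\end{proof}

\end{document}
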